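\documentclass[a4paper]{article}
\usepackage{geometry,amsmath,amssymb,amsthm,hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defi}{Definition}
\theoremstyle{definition}
\newtheorem*{rem}{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\C}{\mathbb C}
\newcommand{\J}{\mathcal J}
\newcommand{\Jp}{\mathcal J^{\bullet}}
\newcommand{\Kp}{K^{\bullet}}
\newcommand{\bu}{\mathbf u}
\newcommand{\bw}{\mathbf w}
\newcommand{\ii}{\mathrm i}
\newcommand{\lra}{\leftrightarrow}
\newcommand{\one}{\mathbf 1}
\newcommand{\tr}{\operatorname{tr}}

\title{Monotone Connectivities in the Planar Random-Cluster Model with Noninteger Weight}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, for every real $q\ge4$ and every $p\in(0,1)$, the probability that the random-cluster model on $\Z^2$ connects the origin to $(n,0)$ is a strictly decreasing, and even completely monotone, function of~$n$. The same holds along the diagonal, and for $q=4\cos^2(\pi/h)$ with $h\ge4$ even. We also find all the $q\ge1$ for which the model on $\Z^2$ is reflection positive: they are the numbers $q\ge4$ and the numbers $4\cos^2(\pi/h)$, $h\ge3$. Monotonicity for the remaining cluster weights, which include Bernoulli percolation, is left open.
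\end{abstract}

\tableofcontents

\section{Introduction}

The random-cluster model interpolates between Bernoulli percolation and the Ising and Potts models through a real parameter, the cluster weight~$q$. Much of its theory is the same for all $q\ge1$. A few basic facts, however, are proved through spins, and are thus tied to integer values of~$q$.

The fact that interests us here is the following: does the probability that the origin is connected to $(n,0)$ decrease with~$n$? For the Ising model, this is part of the inequalities of Messager--Miracle-Sol\'e and Schrader~\cite{MM,Sch}. For all integers $q\ge2$, it follows from the reflection positivity of the Potts model~\cite{FILS}. Without spins, little is known. For percolation, the question is attributed to van den Berg by de Lima, Procacci and Sanchis~\cite{LPS}, who answered it for small~$p$. For $q\ge1$ and subcritical~$p$, Ornstein--Zernike asymptotics~\cite{CIV,BD} give monotonicity from some unspecified distance on. We know of no noninteger~$q$ for which it had been established for all~$n$ and~$p$. The usual route looks closed, since Biskup~\cite{Bis} showed that the random-cluster measure on a lattice torus is reflection positive only when~$q$ is an integer.

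We will see that the plane behaves differently from the torus. On~$\Z^2$, we answer the question positively for every real $q\ge4$, and for a sequence of weights accumulating at~$4$ from below. The result holds at all distances and for all~$p$, including the critical point, and it comes with a spectral representation of the two-point function. We also determine exactly when the measure on~$\Z^2$ is reflection positive.

Our method is to cut the graph along a mirror and to study the cost of sewing the two halves back together. Each half is seen from the cut as a noncrossing partition, in which one block is marked if we follow the cluster of a given vertex. We write the cost of sewing as a scalar product by letting a Markov chain run on the tree of nested clusters and dual clusters. A suitable function of this chain then detects whether two marked blocks end up in the same cluster.

The algebra behind this scalar product is not new. Our two Markov chains are the oriented loops of Baxter, Kelland and Wu~\cite{BKW} and the height models of Andrews, Baxter and Forrester and of Pasquier~\cite{ABF,Pas}, where eigenvectors are already used to change the weight of loops. Positivity of the Temperley--Lieb form is due to Jones and Wenzl~\cite{Jon83,Wen} (see also~\cite{DGG}). Our marked version, Proposition~\ref{gram}(ii), should be seen as an instance of the positivity of annular Temperley--Lieb modules~\cite{Jon01,JR}; we give a direct proof. Our contribution is to bring it to bear on connection probabilities.

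\section{Setting and presentation of the results}

Let $G=(V,E)$ be a finite graph whose edges carry weights $v_e>0$, and let $q>0$. A \emph{configuration} is a subset $\omega\subseteq E$, whose elements are called \emph{open}. Its \emph{clusters} are the connected components of $(V,\omega)$; we write $k(\omega)$ for their number and $a\lra b$ when $a$ and~$b$ lie in the same cluster. With $v^\omega=\prod_{e\in\omega}v_e$, the \emph{random-cluster measure} is
$$\phi_G(\omega)=\frac1{Z_G}\,v^\omega q^{k(\omega)}.$$

On the square lattice, we always take $q\ge1$, $p\in(0,1)$ and $v_e=p/(1-p)$. For a rectangle~$\Lambda$, the \emph{free} measure $\phi^0_\Lambda$ is that of the graph induced on~$\Lambda$. The \emph{wired} measure $\phi^1_\Lambda$ is that of the graph obtained by erasing the edges along the boundary $\partial\Lambda$ and merging its vertices. We will use the following standard facts~\cite[Chapters~4 and~5]{Gri}.
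\begin{itemize}
\item As $\Lambda\uparrow\Z^2$, these measures converge weakly to measures $\phi^0$ and~$\phi^1$. For an increasing event~$A$ depending on the edges of the relevant finite graph, $\phi^0_\Lambda(A)\le\phi^0(A)$ and $\phi^1(A)\le\phi^1_\Lambda(A)$.
\item The measures $\phi^0$ and~$\phi^1$ are invariant under the symmetries of~$\Z^2$, mixing, and positively associated. They give positive probability to every cylinder event.
\item Under either of them, there is almost surely at most one infinite cluster.
\end{itemize}
From now on, $\phi$ is either $\phi^0$ or~$\phi^1$, and $\tau(z)=\phi(0\lra z)$ for $z\in\Z^2$.

\begin{defi}
We set
\begin{align*}
\J&=\{4\cos^2(\pi/h):\ h\ge3\text{ integer}\}\cup[4,\infty),\\
\Jp&=\{4\cos^2(\pi/h):\ h\ge4\text{ even}\}\cup[4,\infty).
\end{align*}
\end{defi}

The values $h=3,4,5,6,8$ give $q=1$, $2$, $(3+\sqrt5)/2$, $3$, $2+\sqrt2$. To treat the axis and the diagonal together, we let $(\bu,\bw)$ be either $((1,0),(0,1))$ or $((1,1),(1,-1))$. We write $\N=\{0,1,\dots\}$ and $\mathbb T=\mathbb R/2\pi\Z$, and agree that $0^0=1$.

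\begin{thm}\label{main}
Let $q\in\Jp$ and $p\in(0,1)$. There is a probability measure~$\nu$ on $[0,1]\times\mathbb T$, giving positive mass to $(0,1)\times\mathbb T$, such that
\begin{equation}\label{spec}
\tau(n\bu+y\bw)=\int\lambda^n e^{\ii\kappa y}\,\nu(d\lambda,d\kappa),\qquad n\in\N,\ y\in\Z.
\end{equation}
In particular, $\tau(n,0)$ and $\tau(n,n)$ are strictly decreasing in $n\in\N$.
\end{thm}

A \emph{mirror} of~$\Z^2$ is a line such that the orthogonal reflection~$\theta$ in this line preserves the lattice. We say that $\phi$ is \emph{reflection positive} in a mirror if $\phi\big[F(\omega)\overline{F(\theta\omega)}\big]\ge0$ for every function~$F$ of finitely many edges, each of which crosses the mirror or lies in a fixed closed half-plane bounded by it.

\begin{thm}\label{class}
Let $q\ge1$ and $p\in(0,1)$. If $q\in\J$, then $\phi$ is reflection positive in every mirror. If $q\notin\J$, it is not reflection positive in the horizontal axis.
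\end{thm}

Both results come from a statement about finite graphs.

\begin{defi}
A finite weighted graph embedded in the sphere is \emph{symmetric} if the reflection~$\theta$ in the equator preserves it together with its weights, and if every edge whose interior meets the equator is of one of two kinds: either it is contained in the equator, or it joins two distinct vertices exchanged by~$\theta$ and meets the equator once.
\end{defi}

We write $E_0$ for the set of edges of these two kinds; each of them is fixed by~$\theta$. We let $E_+$ be the set of the other edges of the upper hemisphere, and $V_+$ the set of vertices of the closed upper hemisphere.

\begin{thm}\label{finite}
Let $G$ be a symmetric graph.
\begin{itemize}
\item[(i)] If $q\in\J$, then $\phi_G\big[F(\omega)\overline{F(\theta\omega)}\big]\ge0$ for every function~$F$ of $\omega\cap(E_+\cup E_0)$.
\item[(ii)] If $q\in\Jp$, then the matrix $\big(\phi_G(a\lra\theta b)\big)_{a,b\in V_+}$ is positive semidefinite.
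\end{itemize}
\end{thm}

Note that (ii) is not a special case of~(i), because a connection may cross the mirror many times. In fact, (ii) is false for $q=1$, whereas (i) is trivial in that case.

We start in Section~\ref{secglue} with the purely combinatorial problem of gluing two partitions. Section~\ref{seccut} proves Theorem~\ref{finite}. In Section~\ref{seclat}, we deduce Theorems~\ref{main} and~\ref{class} and discuss the weights that we cannot reach.

\section{Gluing two partitions}\label{secglue}

Fix $m\ge1$ and set $\delta=\sqrt q$. A partition of $\{1,\dots,m\}$ is \emph{noncrossing} if there are no $i<j<i'<j'$ with $i$, $i'$ in one block and $j$, $j'$ in another. We write $|\pi|$ for the number of blocks of~$\pi$, and $\pi\vee\pi'$ for the finest partition, noncrossing or not, that is coarser than $\pi$ and~$\pi'$. We will study the matrix
$$K(\pi,\pi')=q^{|\pi\vee\pi'|},$$
indexed by noncrossing partitions, and the matrix
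$$\Kp\big((\pi,B),(\pi',B')\big)=q^{|\pi\vee\pi'|}\,\one\{B\text{ and }B'\text{ lie in the same block of }\pi\vee\pi'\},$$
indexed by noncrossing partitions with a marked block.

\subsection{From partitions to loops}

Place the points $1,\dots,2m$ on the real line. They cut it into open intervals $I_0,\dots,I_{2m}$, from left to right. Given a noncrossing partition~$\pi$, we draw semicircles in the upper half-plane as follows: for each block $\{i_1<\dots<i_r\}$, we join $2i_1-1$ to~$2i_r$, and $2i_j$ to $2i_{j+1}-1$ for $1\le j<r$. This is the classical bijection between noncrossing partitions of~$m$ points and noncrossing perfect matchings of~$2m$ points.

The semicircles cut the open half-plane into simply connected \emph{pieces}. Every interval borders exactly one piece, and we write $s(A)\ge1$ for the number of intervals bordering the piece~$A$. Their indices all have the same parity; we call $A$ \emph{black} if they are odd. Black pieces correspond to blocks: the block~$B$ gives the piece~$A_B$ bordered by the intervals $I_{2i-1}$, $i\in B$.

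Now draw $\pi$ above the line and, by reflection, $\pi'$ below it. The semicircles form disjoint loops, whose number we denote by $\ell(\pi,\pi')$. The components of the complement of the loops in the plane are called \emph{regions}. A region is a union of pieces, glued along intervals. In particular, the black regions correspond to the blocks of $\pi\vee\pi'$.

The regions form a rooted tree, with one edge per loop. The root is the unbounded region, which is not black, and the parent of a bounded region lies on the other side of its outer boundary. We write $c(R)$ for the number of children of~$R$, that is, its number of holes.

\begin{lem}\label{euler}
For every region~$R$,
\begin{equation}\label{chi}
\sum_{A\subseteq R}\Big(1-\frac{s(A)}2\Big)=1-c(R),
\end{equation}
where the sum runs over the upper and lower pieces of~$R$. Moreover,
\begin{equation}\label{loops}
q^{|\pi\vee\pi'|}=\delta^{\,|\pi|-m/2}\ \delta^{\,\ell(\pi,\pi')}\ \delta^{\,|\pi'|-m/2}.
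\end{equation}
\end{lem}

\begin{proof}
Each interval of~$R$ borders one upper and one lower piece. The left-hand side of~\eqref{chi} is thus the number of pieces of~$R$ minus its number of intervals. This is the Euler characteristic of~$R$, which equals $1-c(R)$.

A black region is bounded, so it has $1+c(R)$ boundary loops. Every loop borders exactly one black region. Since there are $|\pi|+|\pi'|$ black pieces and $m$ odd intervals, summing over the black regions gives
$$\ell(\pi,\pi')=\sum_{R\text{ black}}\big(2-(1-c(R))\big)=2|\pi\vee\pi'|-\big(|\pi|+|\pi'|-m\big),$$
which is~\eqref{loops}.
\end{proof}

\subsection{Choosing a Markov chain}\label{secchain}

Let $q\in\J$. We are going to choose a set $\Gamma\subseteq\Z$ of \emph{heights}, a finitely supported probability measure~$\mu$ on~$\Gamma$, and a function $S:\Gamma\to(0,\infty)$ such that
$$P(x,x')=\frac{S(x')}{\delta\,S(x)}\,\one\{|x-x'|=1\}$$
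is a Markov kernel on~$\Gamma$. When $q\in\Jp$, we also choose a function $g:\Gamma\to\C$ such that
\begin{equation}\label{g}
Pg=0\qquad\text{and}\qquad\mu P^d|g|^2=1\quad\text{for all }d\in\N.
\end{equation}

\paragraph{The case $q\ge4$.} Write $\delta=t+1/t$ with $t\ge1$. We take $\Gamma=\Z$, $S(x)=t^x$, and for~$\mu$ the Dirac mass at~$0$. Then $P(x,x\pm1)=t^{\pm1}/\delta$, which is a Markov kernel. We set $g(x)=(\ii/t)^x$. We have
$$Pg=\frac{\ii+\ii^{-1}}\delta\,g=0\qquad\text{and}\qquad P|g|^2=\frac{t\cdot t^{-2}+t^{-1}\cdot t^2}\delta\,|g|^2=|g|^2.$$
As $g(0)=1$, this proves~\eqref{g}.

\paragraph{The case $q=4\cos^2(\pi/h)$.} We take $\Gamma=\{1,\dots,h-1\}$ and $S(x)=\sin(\pi x/h)$. This sine vanishes at $0$ and~$h$ and satisfies $S(x-1)+S(x+1)=\delta S(x)$, so $P$ is a Markov kernel. It is reversible for the probability measure $\mu(x)=\frac2hS(x)^2$.

When $h$ is even, we set $g(x)=\sin(\pi x/2)/S(x)$. The numerator vanishes at $0$ and~$h$, and its values at $x-1$ and $x+1$ are opposite. Hence $Pg=0$. As $\Gamma$ contains $h/2$ odd numbers, $\mu|g|^2=1$, and \eqref{g} follows from the stationarity of~$\mu$.

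\subsection{Gluing is a scalar product}

Let $\mathcal X$ be the finite set of sequences $\mathbf x=(x_0,\dots,x_{2m})\in\Gamma^{2m+1}$ such that $\mu(x_0)>0$ and $|x_j-x_{j-1}|=1$ for all~$j$. We think of $x_j$ as the height of the interval~$I_j$. We say that $\mathbf x$ is \emph{compatible} with~$\pi$ if, for each piece~$A$ of~$\pi$, all the intervals bordering~$A$ have the same height, which we then call $x(A)$. For such a sequence, we set
$$\psi_\pi(\mathbf x)=\delta^{\,|\pi|-m/2}\,\sqrt{\frac{\mu(x_0)}{S(x_0)}}\ \prod_A S(x(A))^{1-s(A)/2},
\qquad
\psi_{\pi,B}(\mathbf x)=\psi_\pi(\mathbf x)\,g(x(A_B)).$$
Both functions are zero on the other sequences. The second one is defined only for $q\in\Jp$. We use the standard Hermitian product of~$\C^{\mathcal X}$.

\begin{prop}\label{gram}
\begin{itemize}
\item[(i)] If $q\in\J$, then $K(\pi,\pi')=\langle\psi_\pi,\psi_{\pi'}\rangle$.
\item[(ii)] If $q\in\Jp$, then $\Kp\big((\pi,B),(\pi',B')\big)=\langle\psi_{\pi,B},\psi_{\pi',B'}\rangle$.
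\end{itemize}
In particular, these matrices are positive semidefinite for these values of~$q$.
\end{prop}

\begin{proof}
Draw $\pi$ above the line and $\pi'$ below it. Every region contains an interval. Every loop goes through some point~$j$, where it separates $I_{j-1}$ from~$I_j$, and every such point is on a loop. Consequently, a sequence $\mathbf x\in\mathcal X$ compatible with both partitions is the same thing as an assignment of heights $(x_R)$ to the regions in which the height~$x_0$ of the root satisfies $\mu(x_0)>0$ and the heights of neighboring regions differ by one.

For such a sequence, write $R^-$ for the parent of~$R$. By~\eqref{chi},
\begin{align*}
\psi_\pi(\mathbf x)\,\psi_{\pi'}(\mathbf x)
&=\delta^{\,|\pi|+|\pi'|-m}\,\frac{\mu(x_0)}{S(x_0)}\prod_R S(x_R)^{1-c(R)}\\
&=\delta^{\,|\pi|+|\pi'|-m}\,\mu(x_0)\prod_{R\ne\text{root}}\frac{S(x_R)}{S(x_{R^-})}\\
&=q^{|\pi\vee\pi'|}\,\mu(x_0)\prod_{R\ne\text{root}}P(x_{R^-},x_R).
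\end{align*}
In the last line, we used~\eqref{loops} and the fact that there are $\ell(\pi,\pi')$ regions other than the root. Up to the factor $q^{|\pi\vee\pi'|}$, this is the law of a Markov chain $(X_R)$ indexed by the tree of regions, with initial law~$\mu$ and kernel~$P$. Summing over~$\mathbf x$ gives~(i).

Let now $R$ be the region containing the upper piece~$A_B$, and $R'$ the one containing the lower piece~$A_{B'}$. Thus $R=R'$ if and only if $B$ and~$B'$ lie in the same block of $\pi\vee\pi'$. The same computation gives
$$\langle\psi_{\pi,B},\psi_{\pi',B'}\rangle=q^{|\pi\vee\pi'|}\ \mathbb E\Big[g(X_R)\,\overline{g(X_{R'})}\Big].$$
If $R=R'$ is at depth~$d$ in the tree, the expectation is $\mu P^d|g|^2=1$. If $R\ne R'$, one of the two regions is not an ancestor of the other. Up to complex conjugation, we may suppose that it is~$R$. Condition on the heights of all the regions other than~$R$ and its descendants. This fixes $X_{R'}$, and the conditional mean of $g(X_R)$ is $Pg(X_{R^-})=0$. The expectation thus vanishes, which proves~(ii).
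\end{proof}

\section{Cutting a graph along a mirror}\label{seccut}

Let $G$ be a symmetric graph. A configuration~$\omega$ is described by the three sets
$$\eta=\omega\cap E_0,\qquad\alpha=\omega\cap E_+,\qquad\beta=\theta\omega\cap E_+,$$
and applying~$\theta$ amounts to exchanging $\alpha$ and~$\beta$.

Fix~$\eta$. We subdivide each edge of~$\eta$ that crosses the equator by adding a vertex at the crossing point. This changes neither the number of clusters nor the connections between the original vertices. We call \emph{posts} all the vertices, old or new, that now lie on the equator, and we number them from $1$ to~$m$ along it. They depend only on~$\eta$.

Let $H(\eta,\alpha)$ be the graph whose vertices are the posts and the elements of~$V_+$, and whose edges are those of~$\alpha$, those of~$\eta$ that are contained in the equator, and the upper halves of the subdivided edges. It is embedded in a closed disk, with the posts on the boundary. Its components therefore induce a noncrossing partition $\pi(\eta,\alpha)$ of the posts. We let $k^\circ(\eta,\alpha)$ be the number of its components containing no post, and we set
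$$W(\eta,\alpha)=v^\alpha\,q^{k^\circ(\eta,\alpha)}.$$

The subdivided open graph is the union of $H(\eta,\alpha)$ and of the mirror image of $H(\eta,\beta)$. The vertices common to these two graphs are exactly the posts. The clusters containing a post thus correspond to the blocks of $\pi(\eta,\alpha)\vee\pi(\eta,\beta)$, and
\begin{equation}\label{factor}
Z_G\,\phi_G(\omega)=v^\eta\,W(\eta,\alpha)\,W(\eta,\beta)\,K\big(\pi(\eta,\alpha),\pi(\eta,\beta)\big).
\end{equation}
When $m=0$, the last factor is read as~$1$.

\begin{proof}[Proof of Theorem~\ref{finite}]
For~(i), set
$$U_\eta(\pi)=\sum_{\alpha\,:\,\pi(\eta,\alpha)=\pi}W(\eta,\alpha)\,F(\eta\cup\alpha).$$
By~\eqref{factor} and Proposition~\ref{gram}(i),
$$Z_G\,\phi_G\big[F(\omega)\overline{F(\theta\omega)}\big]=\sum_\eta v^\eta\sum_{\pi,\pi'}U_\eta(\pi)\,\overline{U_\eta(\pi')}\,K(\pi,\pi')\ge0.$$

For~(ii), let $B_a(\eta,\alpha)$ be the set of posts in the component of $a\in V_+$ in $H(\eta,\alpha)$. It is either empty or a block of $\pi(\eta,\alpha)$. For $a,b\in V_+$, an open path from $a$ to~$\theta b$ must contain a post. Hence $a\lra\theta b$ if and only if $B_a(\eta,\alpha)$ and $B_b(\eta,\beta)$ are nonempty and lie in the same block of $\pi(\eta,\alpha)\vee\pi(\eta,\beta)$. Given complex numbers $(c_a)_{a\in V_+}$, set
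$$U_\eta(\pi,B)=\sum_{a\in V_+}\sum_\alpha c_a\,W(\eta,\alpha)\,\one\{\pi(\eta,\alpha)=\pi,\ B_a(\eta,\alpha)=B\}.$$
Then $Z_G\sum_{a,b}c_a\overline{c_b}\,\phi_G(a\lra\theta b)$ is equal to
$$\sum_\eta v^\eta\sum_{(\pi,B),\,(\pi',B')}U_\eta(\pi,B)\,\overline{U_\eta(\pi',B')}\ \Kp\big((\pi,B),(\pi',B')\big),$$
which is nonnegative by Proposition~\ref{gram}(ii).
\end{proof}

\section{Back to the square lattice}\label{seclat}

\subsection{Passing to the limit}

Fix a mirror of~$\Z^2$, with reflection~$\theta$, and let $\Lambda$ be a rectangle invariant under~$\theta$. The graph defining~$\phi^0_\Lambda$ is symmetric, once we add a point at infinity to the plane. So is the graph defining~$\phi^1_\Lambda$: collapsing the complement of the open rectangle to a point gives a sphere, and the merged boundary vertex lies on its equator. Such rectangles exhaust~$\Z^2$. Theorem~\ref{finite}(i) and weak convergence thus give the first assertion of Theorem~\ref{class}. Connections are not local events, so we check their convergence separately.

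\begin{lem}\label{limit}
If $q\in\Jp$, the kernel $\phi(a\lra\theta b)$ is positive semidefinite on the vertices of either closed half-plane bounded by the mirror.
\end{lem}

\begin{proof}
By Theorem~\ref{finite}(ii), it is enough to show that the probability that two given vertices $a$ and~$a'$ are connected in the finite graph converges to $\phi(a\lra a')$. Let $\Lambda\subseteq\Delta$ be rectangles containing $a$ and~$a'$ in their interior.

In the free case, let $C_\Lambda$ be the event that $a$ and~$a'$ are connected within~$\Lambda$. We have
$$\phi^0_\Delta(C_\Lambda)\le\phi^0_\Delta(C_\Delta)\le\phi^0(C_\Delta)\le\phi^0(a\lra a').$$
Letting $\Delta$ and then~$\Lambda$ increase to~$\Z^2$ shows that $\phi^0_\Delta(C_\Delta)\to\phi^0(a\lra a')$.

In the wired case, let $D_\Lambda$ be the event that $a$ and~$a'$ are connected within~$\Lambda$ or are both connected to~$\partial\Lambda$. This is the connection event of the wired graph. It is an increasing event, and $D_\Delta\subseteq D_\Lambda$, so that
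$$\phi^1(D_\Delta)\le\phi^1_\Delta(D_\Delta)\le\phi^1_\Delta(D_\Lambda).$$
In the same way, $\phi^1_\Delta(D_\Delta)\to\phi^1\big(\bigcap_\Lambda D_\Lambda\big)$. On this intersection, either $a\lra a'$ or both vertices lie in infinite clusters. By uniqueness of the infinite cluster, its probability is $\phi^1(a\lra a')$.
\end{proof}

\subsection{Representing the two-point function}

Say that $f:\N\times\Z\to\C$ is \emph{positive definite} if the kernel $\big((n,y),(n',y')\big)\mapsto f(n+n',y'-y)$ is positive semidefinite. We use the representation theorem for bounded positive definite functions on an abelian semigroup with involution~\cite[Theorem~4.2.8]{BCR}. For $\N\times\Z$ with the involution $(n,y)\mapsto(n,-y)$, it says that every bounded positive definite function is of the form $f(n,y)=\int\lambda^ne^{\ii\kappa y}\,d\nu$, for a finite positive measure~$\nu$ on $[-1,1]\times\mathbb T$.

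\begin{proof}[Proof of Theorem~\ref{main}]
Set $f(n,y)=\tau(n\bu+y\bw)$. For $\epsilon\in\{0,1\}$, the line $\frac\epsilon2\bu+\mathbb R\bw$ is a mirror. The vertices $-n\bu+y\bw$, for $n\in\N$ and $y\in\Z$, are all on the same closed side of it, and the reflection sends $-n\bu+y\bw$ to $(n+\epsilon)\bu+y\bw$. By Lemma~\ref{limit} and translation invariance, both $f$ and $(n,y)\mapsto f(n+1,y)$ are positive definite. They are bounded, so they are represented by positive measures $\nu$ and~$\nu'$ on $[-1,1]\times\mathbb T$.

The measures $\lambda\,\nu$ and~$\nu'$ give the same integral to every function $\lambda^ne^{\ii\kappa y}$. By the Stone--Weierstrass theorem, they are equal. Hence $\lambda\,\nu$ is positive, and $\nu$ is carried by $[0,1]\times\mathbb T$. Its total mass is $\tau(0)=1$. This proves~\eqref{spec}.

It remains to see that $\nu$ charges $(0,1)\times\mathbb T$. If it did not, $\tau(n\bu)$ would be constant for $n\ge1$. Let $\rho=\phi(0\lra\infty)$, and let $\Lambda$ be a box centered at~$0$. For large~$n$, the event $0\lra n\bu$ implies that $0\lra\partial\Lambda$ and $n\bu\lra n\bu+\partial\Lambda$. By mixing, $\limsup_n\tau(n\bu)\le\phi(0\lra\partial\Lambda)^2$, and so $\limsup_n\tau(n\bu)\le\rho^2$. On the other hand, uniqueness of the infinite cluster gives
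$$\tau(\bu)=\phi(0\lra\infty,\ \bu\lra\infty)+\phi(0\lra\bu,\ 0\not\lra\infty).$$
The first term is at least~$\rho^2$ by positive association, and the second one is positive because its event contains a cylinder. This is a contradiction.

Finally, $\tau(n\bu)-\tau((n+1)\bu)=\int\lambda^n(1-\lambda)\,d\nu>0$.
\end{proof}

The representation contains more than monotonicity.

\begin{cor}
Let $q\in\Jp$, $p\in(0,1)$, and write $\tau_n=\tau(n\bu)$. For all $n,r\in\N$ and $y\in\Z$, the following holds.
\begin{itemize}
\item[(i)] $\sum_{j=0}^r(-1)^j\binom rj\tau_{n+j}>0$. In particular, $(\tau_n)$ is completely monotone.
\item[(ii)] $\tau_{n+1}^2\le\tau_n\tau_{n+2}$, so that $\tau_{n+1}/\tau_n$ is nondecreasing and converges.
\item[(iii)] $\tau(n\bu+y\bw)\le\tau_n$.
\item[(iv)] $\big|\tau(n\bu+y\bw)-\tau((n+1)\bu+y\bw)\big|\le\tau_n-\tau_{n+1}\le\dfrac{2\,\tau_{\lfloor n/2\rfloor}}{n+2}$.
\end{itemize}
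\end{cor}

\begin{proof}
The sum in~(i) is $\int\lambda^n(1-\lambda)^r\,d\nu$, and (ii) is the Cauchy--Schwarz inequality. Item~(iii) and the first bound of~(iv) follow from $|e^{\ii\kappa y}|=1$. The differences $\tau_j-\tau_{j+1}$ decrease with~$j$, and their sum over the $\lceil n/2\rceil+1$ indices $\lfloor n/2\rfloor\le j\le n$ is at most $\tau_{\lfloor n/2\rfloor}$. This gives the last bound.
\end{proof}

\subsection{The other cluster weights}

We now suppose that $q\ge1$ is not in~$\J$. Then $\delta=2\cos\gamma$, where $\pi/(m+1)<\gamma<\pi/m$ for some integer $m\ge3$.

Recall that the real Temperley--Lieb algebra $\mathrm{TL}_m(\delta)$ has as a basis the noncrossing matchings of $2m$ points, $m$ on the top side of a rectangle and $m$ on its bottom side. Diagrams are multiplied by stacking, each closed loop being replaced with a factor~$\delta$. The diagram $M^*$ is~$M$ upside down, and $\tr M$ is~$\delta$ to the number of loops obtained by joining the top side of~$M$ to its bottom side. If $M$ and~$M'$ are the matchings of two partitions $\pi$ and~$\pi'$, the points being read cyclically around the rectangle, then $\tr(MM'^*)=\delta^{\ell(\pi,\pi')}$.

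We use the Jones--Wenzl idempotent~\cite{Jon83,Wen}: if $\sin(j\gamma)\ne0$ for $1\le j\le m$, there exists $J\in\mathrm{TL}_m(\delta)$ such that
$$J=J^*=J^2\qquad\text{and}\qquad\tr J=\frac{\sin((m+1)\gamma)}{\sin\gamma}.$$
With our choice of~$m$, the hypothesis holds and $\tr(JJ^*)<0$. By~\eqref{loops}, there are thus real numbers $(c_\pi)$ such that
\begin{equation}\label{neg}
\sum_{\pi,\pi'}c_\pi c_{\pi'}K(\pi,\pi')<0.
\end{equation}

\begin{proof}[End of the proof of Theorem~\ref{class}]
We realize each noncrossing partition~$\pi$ of $\{1,\dots,m\}$ in the upper half-plane. For a block~$B$, let $y_B=1+\max B-\min B$. Its \emph{comb} consists of the horizontal segment from $(\min B,y_B)$ to $(\max B,y_B)$ and of the vertical segments from $(i,0)$ to $(i,y_B)$, $i\in B$. Given two blocks, either their spans are disjoint, or one lies between two consecutive elements of the other and has a lower comb. The combs are therefore vertex-disjoint, and they induce the partition~$\pi$ on the vertices $(i,0)$.

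Let $\Lambda=\{1,\dots,m\}\times\{-m,\dots,m\}$, and let $\theta$ be the reflection in the horizontal axis. Consider the edges that lie in the closed upper half-plane and have an endpoint in~$\Lambda$. Let $\mathcal A_\pi$ be the event that, among these edges, the open ones are exactly those of the combs of~$\pi$.

The event $\mathcal A_\pi\cap\theta\mathcal A_{\pi'}$ prescribes the state of every edge with an endpoint in~$\Lambda$, and forces all the edges leaving~$\Lambda$ to be closed. Conditionally on these being closed, the configuration in~$\Lambda$ has law~$\phi^0_\Lambda$: this is clear in any large rectangle, and passes to the limit. By~\eqref{factor} with $\eta=\varnothing$, there are positive numbers $C$ and~$(W_\pi)$ such that
$$\phi(\mathcal A_\pi\cap\theta\mathcal A_{\pi'})=C\,W_\pi W_{\pi'}\,K(\pi,\pi').$$
By~\eqref{neg}, the function $F=\sum_\pi c_\pi W_\pi^{-1}\one_{\mathcal A_\pi}$ satisfies $\phi[F(\omega)F(\theta\omega)]<0$.
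\end{proof}

\begin{rem}
We do not know whether $\tau(n,0)$ is monotone for all~$p$ when $q\in[1,4)\setminus\Jp$. In particular, van den Berg's question for percolation is not settled here, and it cannot be reached by extending Theorem~\ref{finite}(ii), which is false for every $q<2$.

To see this, take a cycle $u$, $a$, $w$, $\theta a$ with $u$ and~$w$ on the equator and all weights equal to~$1$. With coefficients $c_u=c_w=c$ and~$c_a$, the vector $U_\varnothing$ of Section~\ref{seccut} takes the value $2c+c_a$ on the marked one-block partition, and the value $(2+q)c+c_a$ on each of the two marked two-block partitions. Any pair $(r,r')$ of real values arises in this way. The corresponding quadratic form is $q\,r^2+4q\,rr'+2q^2r'^2$, whose determinant $2q^2(q-2)$ is negative.
\end{rem}

\end{document}
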